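\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[left=1.3in,top=1.2in,right=1.3in,bottom=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{theoremintro}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\mm}{\mathfrak m}
\newcommand{\kb}{\bar k}
\DeclareMathOperator{\dv}{div}

\usepackage{hyperref}

\begin{document}

\title[The local-global principle for isotropy]{The local-global
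principle for isotropy of large quadratic forms over finitely
generated fields of odd characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be the function field of an $n$-dimensional variety over a
finite field of odd characteristic.  We show that a quadratic form
over $K$ in at least $2^n+7n+15$ variables is isotropic as soon as it
is isotropic over the completion at every divisorial valuation.  For
$n \geq 6$ this range contains $2^{n+1}$, the largest dimension of an
anisotropic form over $K$.  The proof uses inseparable covers to
construct a geometrically irreducible family of isotropic vectors.
\end{abstract}

\maketitle

\section*{Introduction}

Over a global field, the Hasse--Minkowski theorem reduces the isotropy
of a quadratic form to its isotropy over the completions.  The global
fields of positive characteristic are the function fields of curves
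over finite fields, and one would like to know what remains of the
theorem when the curve is replaced by a variety of higher dimension.
Over algebraically closed constants there are strong negative results.
Auel and Suresh~\cite{AS} treated function fields of transcendence
degree $n \geq 2$ over an algebraically closed field of characteristic
$\neq 2$ that is not algebraic over a finite field.  Over each of them
they found an anisotropic form of the maximal dimension $2^n$ that is
isotropic at every discrete valuation.

We show that over finite fields the opposite is true, once $n$ is
large enough.  Let $K$ be finitely generated of transcendence degree
$n$ over $\F_p$, with $p$ odd.  A discrete valuation $v$ on $K$ is
\textsl{divisorial} if it is defined by a prime divisor on some normal
projective model of $K$.  We call a nondegenerate quadratic form over
$K$ \textsl{locally isotropic} if it has a nontrivial zero over the
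completion $K_v$ for every divisorial valuation $v$.

\begin{theoremintro}
\label{thm:main}
Let $K$ be a finitely generated field of transcendence degree $n$ over
a finite field of odd characteristic.  Every locally isotropic
quadratic form over $K$ of dimension at least $2^n+7n+15$ is
isotropic.  In particular, if $n \geq 6$, the local-global principle
for isotropy holds over $K$ in the maximal dimension $2^{n+1}$.
\end{theoremintro}

The field $K$ has $u$-invariant $2^{n+1}$, and by Tsen--Lang
theory~\cite{lang} a form of dimension $>2^n$ becomes isotropic after
an extension of the constants.  For $n \geq 6$, the theorem covers all
but $7n+14$ of the $2^n$ dimensions between these two bounds.  For
$n \leq 5$ it gives nothing beyond the $u$-invariant.  There is no
hypothesis on the form or on its ramification, and $K$ is not assumed
to have a smooth projective model.  When the ramification lies on a
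strict normal crossings divisor of such a model, the theorem becomes a
finite criterion in terms of residue forms
(Corollary~\ref{cor:criterion}).

The earlier positive results known to us in arbitrary transcendence
degree concern forms whose isotropy is governed by a cohomology class.
Closest to Theorem~\ref{thm:main} is the case of $(n+1)$-fold Pfister
forms and their neighbors.  It follows from the Milnor conjectures and
the cohomological Hasse principle conjectured by Kato~\cite{kato} and
proved by Kerz and Saito~\cite{KS}, see also Jannsen~\cite{jannsen}.
For general forms, local-global principles are known over function
fields of curves over complete fields, by Harbater, Hartmann, and
Krashen~\cite{HHK}, Colliot-Th\'el\`ene, Parimala, and
Suresh~\cite{CTPS}, and Mehmeti~\cite{mehmeti}, and over certain
two-dimensional henselian domains by Hu~\cite{hu}.  The choice of
valuations matters.  If one uses only the valuations of
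$\F_p(x_1,\dotsc,x_n)$ that are trivial on $\F_p(x_1,\dotsc,x_{n-1})$,
then for $n \geq 2$ Cassady~\cite{cassady} has counterexamples in every
dimension $r$ with $2^n<r\leq 2^{n+1}$.

We obtain an isotropic vector by finding a geometrically irreducible
component in a space of solutions, and then applying the theorems of
Lang--Weil and Springer.  The search for such components is a familiar
method for curves on varieties and for sections over a curve, see
\cite{kollar_szabo}, \cite{dJHS}, \cite{tian}.  Over a base of higher
dimension the difficulty is to produce unobstructed solutions.  Our
main tool for this is the observation that in characteristic $p$ every
function is nearly a square.  Indeed, if $Q=2m+1$ is a large power of
$p$ and $\varphi=f^{1/Q}$, then $f=\varphi^m\cdot\varphi^{m+1}$ is a
product of two factors of almost the same degree, over an extension of
odd degree.  This allows $O(n)$ of the variables to cancel the value of
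the form on the remaining ones, which stay general enough to kill the
obstructions.

The local hypothesis is used in \S\ref{sec:plane}, to find one plane
that is almost hyperbolic at all valuations where the Witt index is
small.  In \S\ref{sec:gluing} we glue almost isotropic subspaces along
the divisor where this plane is of no use.  The surjectivity statement
that removes the obstructions is proved in \S\ref{sec:frobenius}.  We
prove Theorem~\ref{thm:main} in \S\ref{sec:proof} and give some
consequences in \S\ref{sec:consequences}.

\section{Alterations and local Witt indices}
\label{sec:local}

Let $q$ be a quadratic form on a $K$-vector space $V$ of dimension $r$,
and put $b(x,y)=q(x+y)-q(x)-q(y)$.  From now on all valuations are
divisorial, and $i(v)$ denotes the Witt index of $q$ over $K_v$.  We
use two classical facts.  By Springer's theorem
\cite[Ch.~VII, \S2]{lam}, the Witt index does not change in an
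extension of odd degree.  By \cite{lang}, an anisotropic form over a
field of transcendence degree $d$ over $\F_p$ has dimension at most
$2^{d+1}$, and at most $2^d$ if the field contains $\overline{\F}_p$.

Let $k$ be the union of the extensions of odd degree of the field of
constants of $K$.  It is infinite and perfect, it has no nontrivial
extension of odd degree, and its absolute Galois group has a
topological generator $\sigma$.  By the Lang--Weil
estimates~\cite{LW}, the $k$-points of a geometrically irreducible
$k$-variety are Zariski dense.  Replacing $K$ by $Kk$ preserves
anisotropy and local isotropy.  So Theorem~\ref{thm:main} will follow
once we derive a contradiction from the following assumption, which is
in force until the end of \S\ref{sec:proof}.
\begin{quote}
$(*)$ \ The extension $K/k$ is regular and finitely generated of
transcendence degree $n$, the form $q$ is anisotropic and locally
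isotropic, and $r \geq 2^n+7n+15$.
\end{quote}
Assumption $(*)$ is preserved when $K$ is replaced by a finite
extension of odd degree.  A \textsl{model} is a normal projective
$k$-variety with function field $K$.  As $k$ has no extensions of odd
degree, Gabber's theorem on alterations of degree prime to $2$ reads as
follows.

\begin{theorem}[{Gabber, see \cite[Theorem~2.1]{IT}}]
\label{thm:gabber}
Let $X$ be a model and $T \subsetneq X$ a closed subset.  There is a
smooth connected projective $k$-variety $X_1$ and a generically finite
surjection $X_1 \to X$ of odd degree such that the preimage of $T$ is
a strict normal crossings divisor.
\end{theorem}

Suppose that $X$ is a smooth model, and that the coefficients of a
diagonalization of $q$ have even order along all prime divisors outside
a strict normal crossings divisor $D$.  Let $\xi \in X$ be a point of
codimension $d \geq 1$, and let $t_1,\dotsc,t_c$ be local equations of
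the components of $D$ through $\xi$.  We call $\xi$ a \textsl{stratum
point} if $c=d$.  There are finitely many stratum points.  After
rescaling the basis vectors, we can write
\begin{equation}
\label{eq:blocks}
q=\mathop{\perp}_{\gamma\in\{0,1\}^c} t^\gamma q_\gamma
\end{equation}
with each $q_\gamma$ unimodular over $\cO_{X,\xi}$.  The reductions
$\bar q_\gamma$ over $\kappa(\xi)$ are the \textsl{residue forms} at
$\xi$.  Let $v_\xi$ be the $\mm_\xi$-adic valuation, which is
divisorial.

\begin{lemma}
\label{lem:blocks}
In this situation the following hold.
\begin{enumerate}
\item[(a)] The index $i(v_\xi)$ is the sum of the Witt indices of the
$\bar q_\gamma$.  Over $\widehat\cO_{X,\xi}$, the quadratic module
\eqref{eq:blocks} has a totally isotropic direct summand of rank
$i(v_\xi)$.
\item[(b)] We have $i(v)\geq i(v_\xi)$ for every $v$ with center $\xi$.
\item[(c)] If $\xi$ is not a stratum point, then
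$i(v_\xi)\geq (r-2^n)/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Hensel's lemma, over $\widehat\cO_{X,\xi}$ each $q_\gamma$ is the
sum of a hyperbolic form and a form $q'_\gamma$ with anisotropic
reduction.  The form $\perp T^\gamma \bar q'_\gamma$ is anisotropic
over the rational function field $\kappa(\xi)(T_1,\dotsc,T_d)$.  The
two residue forms of $\perp t^\gamma q'_\gamma$ at $v_\xi$ become
similar to subforms of it, so $\perp t^\gamma q'_\gamma$ is anisotropic
at $v_\xi$.  This proves (a).  Part (b) follows by means of the map
$\widehat\cO_{X,\xi}\to\widehat\cO_v$.  Finally, each $q'_\gamma$ has
dimension at most $2^{n-d+1}$.  If $c<d$, their dimensions add up to at
most $2^n$, which gives (c).
\end{proof}

Let $\Sigma$ be the set of valuations $v$ with $i(v)<3n+6$.  Under a
finite extension of $K$, the elements of the new set $\Sigma$ restrict
to elements of the old one.

\begin{cor}
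\label{cor:centers}
The valuations in $\Sigma$ have only finitely many centers on any given
model.
\end{cor}
\begin{proof}
Apply Theorem~\ref{thm:gabber} to the model and to the zeros and poles
of the coefficients of $q$.  Let $K_1=k(X_1)$ and $v\in\Sigma$.  As
$\cO_v$ is excellent, the local degrees of $K_1/K$ above $v$ add up to
$[K_1:K]$.  So $v$ has an extension $v_1$ of odd local degree, and
$i(v_1)=i(v)<(r-2^n)/2$.  By Lemma~\ref{lem:blocks}, the center of
$v_1$ is a stratum point of $X_1$.
\end{proof}

\section{An almost hyperbolic plane}
\label{sec:plane}

By a \textsl{divisor} we mean a Cartier divisor on some model,
identified with its pullbacks.  Thus a divisor $A$ has a value $v(A)$
at each valuation, and $A\geq A'$ means that $v(A)\geq v(A')$ for all
$v$.  The minimum of two effective divisors becomes Cartier on blowing
up the sum of their ideals.  Hence minima and maxima of finitely many
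divisors are again divisors.  We regard $\cO(A)$ as a subsheaf of $K$.

Fix an orthogonal basis $\epsilon_1,\dotsc,\epsilon_r$ of $V$.  Choose
divisors $A_0$ and $D$ such that the divisors
$D_i=\dv q(\epsilon_i)+2A_0$ satisfy $0\leq D_i\leq D$.  We consider
only models on which $A_0$ and $D$ are defined.  The vector bundle
$\cE=\bigoplus\cO(-A_0)\epsilon_i$ and its dual with respect to $b$ are
subsheaves of $V$, and
\begin{equation}
\label{eq:lattice}
\cE\subset\cE^\vee\subset\cE(D).
\end{equation}
A subspace $W$ of $V$, or of $V\otimes_k\kb$, is \textsl{regular} on an
open set $U$ if $W\cap\cE$ is a subbundle of $\cE$ over $U$, or over
$U_{\kb}$.

Let $\Pi\subset V$ be a nonzero subspace.  On a suitable model,
$\Pi\cap\cE$ is a subbundle and the nonzero ideal
$b(\Pi\cap\cE,\Pi\cap\cE)$ is invertible.  We write this ideal as
$\cO(-\delta(\Pi))$.  The effective divisor $\delta(\Pi)$ measures how
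close $\Pi$ is to being totally isotropic.  It can only increase when
$\Pi$ is replaced by a subspace.

All our general position arguments are instances of the next lemma.
Since $k$ is infinite, general sections can be chosen over $k$ even
when the conditions are imposed over $\kb$.

\begin{lemma}
\label{lem:general}
Let $\cM\to\cM'$ be a map of vector bundles on a variety of dimension
$n$, of rank at least $\rho$ at every point.  Let $W$ be a
finite-dimensional space of sections generating $\cM$.  If
$|s-\rho|\geq n$, then the images in $\cM'$ of $s$ general elements of
$W$ have rank at least $\min(s,\rho)$ at every point.  The same holds
if these elements are added to $s$ fixed sections of $\cM$.
\end{lemma}
\begin{proof}
The $s\times\rho$ matrices that are not of maximal rank have
codimension $|s-\rho|+1$.  So the choices that fail at a given point
have codimension $>n$ in $W^s$.
\end{proof}

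\begin{lemma}
\label{lem:cover}
Let $X$ be a smooth model on which the support of $D$ has strict normal
crossings.  Let $A\geq 0$ be a divisor on a model over $X$, and let
$T\subset X$ be the image of its support.  Suppose that
$1\leq s\leq r-n$ and that $i(v_\xi)\geq s$ for all $\xi\in T$.
\begin{enumerate}
\item[(a)] There are subspaces $\Pi_1,\dotsc,\Pi_n\subset V$ of
dimension $s$ with $\sum_j\delta(\Pi_j)\geq A$.
\item[(b)] Let $U\subset X$ be an open set disjoint from $T$ and $D$,
and let $P\subset V$ be a plane regular on $U$.  If $s\geq n+2$, we can
arrange that each $\Pi_j\cap P^\perp$ has dimension $s-2$ and is
regular on $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
The bundle $\cE'=\bigoplus\cO(-A_0+\lfloor D_i/2\rfloor)\epsilon_i$
contains $\cE$, agrees with it outside $D$, and has the local form
\eqref{eq:blocks}.  Let $\xi$ run through the generic points of $T$.
Over $\operatorname{Spec}\cO_{X,\xi}$, the support of $A$ lies in the
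closed fiber.  So there is an integer $\ell$ such that
$v(\mm_\xi^\ell)\geq v(A)$ whenever $\cO_{X,\xi}\subset\cO_v$.

Let $H$ be sufficiently ample.  By Lemma~\ref{lem:blocks}(a) and the
Chinese remainder theorem, there are $s$ sections of $\cE'(H)$ that,
modulo each $\mm_\xi^\ell$, form a basis of a totally isotropic direct
summand.  Let $\Pi_1$ be their span.  If $\cO_{X,\xi}\subset\cO_v$,
these sections generate $\Pi_1\cap\cE'$ at $v$, after trivializing
$\cO(H)$.  As $\cE\subset\cE'$, we get $v(\delta(\Pi_1))\geq v(A)$.
Therefore the image of the support of $\max(0,A-\delta(\Pi_1))$ lies in
$T$ and contains no generic point of $T$.  We repeat the construction
with this divisor in place of $A$.  Since $\dim T\leq n-1$, after $n$
steps we reach the zero divisor, which proves (a).

At each step we are free to add general sections of
$\mathcal I_T^\ell\cE'(H)$.  These generate $\cE(H)$ on $U$.  By
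Lemma~\ref{lem:general}, the $s$ sections are then independent at every
point of $U$, and their pairing with $P\cap\cE$ has rank $2$ there.
This proves (b).
\end{proof}

The proof of the next proposition is the only place where local
isotropy is used.

\begin{prop}
\label{prop:plane}
After an extension of odd degree, there are independent vectors
$e,w\in V$ with $b(e,w)=1$ such that, for all $v\in\Sigma$,
\[
v(q(e))\geq 10\,v(D),\qquad v(q(w))\geq -2\,v(D).
\]
\end{prop}
\begin{proof}
By Theorem~\ref{thm:gabber}, we may assume that there is a model as in
Lemma~\ref{lem:cover}.  As $q$ is locally isotropic, that lemma gives
lines $\Pi_1,\dotsc,\Pi_n$ with $\sum\delta(\Pi_j)\geq(12n+10)D$.  We
will merge them into a single line.

For a nonzero polynomial $\Phi\in K[T_1,\dotsc,T_r]$, let $v(\Phi)$ be
the least value of a coefficient.  For general $\tau\in k^r$ we have
\begin{equation}
\label{eq:gauss}
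v(\Phi(\tau))=v(\Phi)\quad\text{for all } v\in\Sigma.
\end{equation}
To see this, take a model on which the coefficients generate an
invertible sheaf.  It suffices that $\Phi(\tau)$ generate this sheaf at
the centers of $\Sigma$, which are finite in number by
Corollary~\ref{cor:centers}.  By the same corollary we may rescale the
basis so that $\cE_v=\cO_v^r$ for all $v\in\Sigma$.  Applying
\eqref{eq:gauss} to linear forms, we see that every line in $V$ has a
generator $x$ that is primitive in $\cO_v^r$ for all $v\in\Sigma$.  For
such $x$ and $v$, writing $d=v(D)$, we have $v(\delta(Kx))=v(q(x))$ and
$v(b(x,T))\leq d$.

Let $e_1,e_2$ be two such primitive vectors.  We claim that there is a
vector $e_3\neq 0$ with
\begin{equation}
\label{eq:merge}
v(\delta(Ke_3))\geq v(q(e_1))+v(q(e_2))-12d
\quad\text{for all } v\in\Sigma.
\end{equation}
Consider $\Phi(T)=q(T)b(e_1,e_2)-b(e_1,T)b(e_2,T)$.  We first check
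that $v(\Phi)\leq 3d$.  If $v(b(e_1,e_2))>2d$, the second term shows
that $v(\Phi)\leq 2d$.  Otherwise, note that $e_1^\perp\cap\cE_v$ and
$e_1^\perp\cap\cE_v^\vee$ are direct summands of corank one in dual
modules of rank $r\geq 3$, so their pairing takes a unit value.  By
\eqref{eq:lattice} and polarization, some $z\in e_1^\perp\cap\cE_v$ has
$v(q(z))\leq d$.  Then $v(\Phi)\leq v(\Phi(z))\leq 3d$.

Take $\tau$ as in \eqref{eq:gauss} and put
\[
e'=q(\tau)e_1-b(e_1,\tau)\tau,\qquad
\beta=b(e',e_2)=\Phi(\tau),\qquad
e_3=\beta e'-q(e')e_2.
\]
Direct computation gives
\[
q(e')=q(\tau)^2q(e_1),\qquad q(e_3)=q(e')^2q(e_2),\qquad
b(e_3,e_2)=\beta^2-2q(e')q(e_2).
\]
In particular $e_3\neq 0$, since $q$ is anisotropic.  If
$v(q(e_1))+v(q(e_2))\leq 6d$, then \eqref{eq:merge} is trivial.
Otherwise $v(b(e_3,e_2))=2v(\beta)\leq 6d$.  So $e_3$ is a primitive
vector times a scalar of value at most $6d$, and \eqref{eq:merge}
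follows from the formula for $q(e_3)$.

Applying \eqref{eq:merge} $n-1$ times, we obtain a primitive vector $e$
with $v(q(e))\geq 10d$ for all $v \in \Sigma$.  We take
$w=\tau/b(e,\tau)$ for a general $\tau \in k^r$.
\end{proof}

\section{Gluing along a divisor}
\label{sec:gluing}

Let $P$ be the plane spanned by $e$ and $w$.  As $q$ is anisotropic,
$V=P\perp P^\perp$.  The effective divisor
\[
G_0=\max\bigl(0,\ 10D-\dv q(e),\ -2D-\dv q(w)\bigr)
\]
has value zero on $\Sigma$.

Over $K\kb$, the Witt index of $P^\perp$ is at least
$(r-2-2^n)/2\geq 3n+5$.  Choose a totally isotropic subspace
$\Lambda_0\subset P^\perp\otimes\kb$ of dimension $3n+5$.  We can join
it to its conjugate by a chain
\[
\Lambda_0\supset\Lambda'_1\subset\Lambda_1\supset\dotsb\supset
\Lambda'_l\subset\Lambda_l=\sigma\Lambda_0
\]
of totally isotropic subspaces of $P^\perp\otimes\kb$, with
$\dim\Lambda_j=3n+5$ and $\dim\Lambda'_j=3n+4$.  Indeed, if
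$\Lambda_{j-1}\neq\sigma\Lambda_0$, pick
$x\in\sigma\Lambda_0\smallsetminus\Lambda_{j-1}$.  Let $\Lambda'_j$ be
a hyperplane of $\Lambda_{j-1}$ that is orthogonal to $x$ and contains
$\Lambda_{j-1}\cap\sigma\Lambda_0$.  The span $\Lambda_j$ of
$\Lambda'_j$ and $x$ has a larger intersection with $\sigma\Lambda_0$.

Take a model on which $G_0$ is defined.  Choose a dense open subset,
disjoint from $D$ and $G_0$, on which $P\cap\cE$ is an orthogonal
summand of $\cE$ and all members of the chain are regular.  Apply
Theorem~\ref{thm:gabber} to its complement and replace $K$ by the
resulting extension.  We obtain a smooth model $X$ on which the
preimage of the complement has strict normal crossings.  Let $G_1$ be
the sum of those components of this preimage that are not components of
$D$.  Let $G_2$ be a general very ample divisor, and put
\[
G=G_0+G_1+G_2,\qquad U=X\smallsetminus\operatorname{Supp}(D+G).
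\]
Then
\begin{equation}
\label{eq:plane}
\dv q(e)\geq 10D-G,\qquad \dv q(w)\geq -2D-G.
\end{equation}
Moreover $i(v_\xi)\geq 3n+6$ at every point $\xi$ of $G$.  On $G_0$
this holds because $v_\xi\notin\Sigma$.  On $G_1+G_2$ it follows from
Lemma~\ref{lem:blocks}(c), as this divisor contains no stratum point of
$D$.

From here on we change $X$ only by normalized blowups with centers
disjoint from $U$, and we call the results \textsl{compactifications}.
Since $G_2$ is ample on $X$, every compactification carries an ample
divisor supported outside $U$.  If $W$ is regular on $U$, then
$W\cap\cE$ and $W\cap\cE^\vee$ become subbundles of $\cE$ and
$\cE^\vee$ on a compactification.  For this, blow up the Fitting ideals
of the quotient sheaves \cite[I, \S5.4]{RG}, together with their Galois
conjugates if $W$ is defined over $\kb$.  In particular, we may assume
that $\cC=P^\perp\cap\cE$ is a subbundle.

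\begin{prop}
\label{prop:glue}
On some compactification there is a locally free subsheaf
$\cN\subset\cE^\vee$ of rank $2n+1$, with generic fiber
$N\subset P^\perp$, that has the following properties.
\begin{enumerate}
\item[(a)] We have $b(\cN,\cN)\subset\cO(2D-4G)$.
\item[(b)] The pairing $\cN\times\cC\to\cO$ has rank at least $n+1$ at
every point.
\item[(c)] For each member $\Lambda$ of the chain, the subspace
$\Gamma=\Lambda\cap N^\perp$ has codimension $2n+1$ in $\Lambda$.  The
subspaces $\Gamma$, $P\oplus N$, and $P\oplus N\oplus\Gamma$ are
regular on $U$.
\end{enumerate}
These properties persist when $\cN$ is pulled back to a higher
compactification.
\end{prop}
\begin{proof}
Apply Lemma~\ref{lem:cover} with $A=4nG$ and $s=3n+6$, and intersect
with $P^\perp$.  We obtain subspaces $\Pi_1,\dotsc,\Pi_n\subset
P^\perp$ of dimension $3n+4$, regular on $U$, with
$\sum\delta(\Pi_j)\geq 4nG$.  Put
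\[
\delta_j=\min(4G,\delta(\Pi_j)),\qquad
B_j=\max(0,\delta_1,\dotsc,\delta_j).
\]
Then $B_0=0$ and $B_n=4G$.  All these divisors are defined on a
compactification, because the ideals
$b(\Pi_j\cap\cE,\Pi_j\cap\cE)+\cO(-4G)$ are trivial on $U$.

Starting from $\cN_0=0$, we construct locally free sheaves
$\cN_j\subset\cE^\vee$ of rank $2n+1$ for $1\leq j\leq n$, with generic
fibers $N_j\subset P^\perp$.  They will satisfy (b), (c), and
$b(\cN_j,\cN_j)\subset\cO(2D-B_j)$.  For $j<n$ we also require that
$\Pi_{j+1}\cap N_j^\perp$ be regular on $U$.  Then $\cN=\cN_n$ proves
the proposition.

Suppose that $\cN_{j-1}$ is given.  The subspace
$\Pi=\Pi_j\cap N_{j-1}^\perp$ has dimension at least $n+3$.  After
blowing up, $\Pi\cap\cE^\vee$ is a subbundle of $\cE^\vee$.  Consider
the sum map
\[
\cM=\cN_{j-1}(B_{j-1}-B_j)\oplus(\Pi\cap\cE^\vee)(\delta_j-B_j)
\oplus\cC(-4G)\longrightarrow\cE^\vee .
\]
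The first two summands are orthogonal to each other, and
$\Pi\cap\cE^\vee\subset(\Pi_j\cap\cE)(D)$.  The third summand pairs
with $\cE^\vee$ into $\cO(-4G)$.  It follows that
$b(\cM,\cM)\subset\cO(2D-B_j)$.

The map $\cM\to\cC^\vee$ has rank at least $n+1$ everywhere.  Indeed,
the effective divisors $B_j-B_{j-1}$ and $B_j-\delta_j$ have minimum
zero, so their supports are disjoint.  Outside the second support we
use the second summand, noting that the kernel of $\cE^\vee\to\cC^\vee$
has rank $2$.  This covers all points if $j=1$.  If $j>1$, outside the
first support we use (b) for $\cN_{j-1}$.  Over $U$, the image of $\cM$
is all of $\cC$.

Let $H$ be sufficiently ample, and map $\cN_j=\cO(-H)^{2n+1}$ to $\cM$
by general sections.  Lemma~\ref{lem:general} gives (b).  Now let
$\Lambda$ be a member of the chain, or $\Pi_{j+1}$.  Over $U$, the
bundle $\cM$ maps onto $(\Lambda\cap\cE)^\vee$ and onto
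$\cC/(\Lambda\cap\cE)$, and both of these have rank at least $3n+1$.
By Lemma~\ref{lem:general}, the maps from $\cN_j$ to both are injective
on every fiber over $U$.  So $\cN_j$ embeds in $\cE^\vee$, and (c) and
the regularity of $\Pi_{j+1}\cap N_j^\perp$ follow.
\end{proof}

\section{Surjectivity on Frobenius covers}
\label{sec:frobenius}

In this section, $X$ is any normal projective variety of dimension $n$
over $\kb$.  For a power $Q$ of $p$, let $X^{1/Q}\to X$ be the
normalization in $\kb(X)^{1/Q}$.  We use the same symbol for a vector
bundle on $X$ and for its pullback.  Taking $Q$th powers identifies
$H^i(X^{1/Q},\cO(A))$ with $H^i(X,\cO(QA))$.

The first lemma accounts for the term $2^n$ in
Proposition~\ref{prop:surjective}.  Over the complex numbers it is due
to Fr\"oberg, Ottaviani, and Shapiro~\cite{FOS}.  We give a proof valid
in any characteristic, using the standard device of degenerating the
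coefficients according to a convex function.

\begin{lemma}
\label{lem:forms}
For every $d\geq 1$ there are $2^n$ forms of degree $d$ in
$\kb[x_0,\dotsc,x_n]$ whose ideal contains all forms of degree $2d$.
\end{lemma}
\begin{proof}
By taking partial sums of exponents, we index the monomials of degree
$d$ by $S_d=\{\alpha\in\Z^n: 0\leq\alpha_1\leq\dotsb\leq\alpha_n\leq
d\}$, so that multiplication corresponds to addition.  For
$\varepsilon\in\{0,1\}^n$ and $c\in\kb$, put
\[
f_\varepsilon=\sum_{\alpha\in S_d}c^{|2\alpha-\varepsilon|^2}x^\alpha ,
\]
where $|\cdot|$ is the Euclidean norm.  Each $\mu\in S_{2d}$ can be
written uniquely as $2\beta+\varepsilon$ with $\beta\in\Z^n$, and then
both $\beta$ and $\beta+\varepsilon$ lie in $S_d$.  We attach to $\mu$
the form $x^\beta f_\varepsilon$.  Its coefficient at $x^{\mu'}$ is
either $0$ or $c^{|2\mu'-\mu|^2}$, and it is the latter if $\mu'=\mu$.
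For a permutation $\pi$ of $S_{2d}$ we have
\[
\sum_\mu|2\pi(\mu)-\mu|^2=\sum_\mu|\mu|^2+2\sum_\mu|\pi(\mu)-\mu|^2 .
\]
So in the determinant of the matrix of coefficients, the identity is
the only permutation that contributes the lowest power of $c$.  The
determinant is therefore nonzero for general $c$.
\end{proof}

\begin{lemma}
\label{lem:vanishing}
Let $\cK$ be a vector bundle and $M$ an ample divisor on $X$.  For each
sufficiently large $m$, we have $H^1(X^{1/Q},\cK(mM))=0$ for all
sufficiently large $Q$.
\end{lemma}
\begin{proof}
Take a left resolution of $\cK$ whose $i$th term is a sum of copies of
$\cO(-a_iM)$.  It is locally split, so it stays exact on $X^{1/Q}$.  It
thus suffices that $H^{i+1}(X,\cO(Q(m-a_i)M))=0$ for $0\leq i<n$.  If
$m>a_0,\dotsc,a_{n-1}$, this holds for large $Q$ by Serre vanishing.
\end{proof}

\begin{prop}
\label{prop:surjective}
Let $b\colon\cB\times\cA\to\cO$ be a pairing of vector bundles on $X$,
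of rank at least $2^n+n$ at every point.  Let $H$ be ample and $M$ very
ample.  Put $L=H+mM$, with $m$ sufficiently large.  Then there is a
section $y\in H^0(X,\cB(L))$ such that
\[
b(y,-)\colon H^0(X^{1/Q},\cA(L))\longrightarrow H^0(X^{1/Q},\cO(2L))
\]
is surjective for all sufficiently large $Q$.
\end{prop}
\begin{proof}
Fix $a\geq n+1$ such that $\cB(H+aM)$ is globally generated.  By
Lemma~\ref{lem:general}, general sections $s_1,\dotsc,s_{2^n}$ of this
bundle define a surjection $\cA\to\cO(H+aM)^{2^n}$.  Applying
Lemma~\ref{lem:vanishing} to its kernel twisted by $H$, we find that
\begin{equation}
\label{eq:first}
H^0(X^{1/Q},\cA(L))\longrightarrow
H^0(X^{1/Q},\cO(2H+(m+a)M))^{2^n}
\end{equation}
is surjective for $m$ large and then $Q$ large.

Choose a finite map $\pi\colon X\to\P^n$ with $\pi^*\cO(1)=\cO(M)$.
Let $f_1,\dotsc,f_{2^n}$ be forms of degree $m-a$ as in
Lemma~\ref{lem:forms}, and put $y=\sum f_is_i$.  Every monomial of
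degree $2mQ$ is divisible by the $Q$th power of a monomial of degree
$2m-n-1\geq 2(m-a)$.  It therefore lies in the ideal generated by the
$f_i^Q$.  For large $Q$, the sheaf $\pi_*\cO(2QH)$ is $0$-regular by
Serre vanishing.  So $H^0(X,\cO(2QL))$ is spanned by the products of
$H^0(X,\cO(2QH))$ with the monomials of degree $2mQ$, see
\cite[\S1.8]{lazarsfeld}.  Hence
\[
H^0(X,\cO(2QL))=\sum_i f_i^Q\,H^0(X,\cO(2QH+(m+a)QM)).
\]
Taking $Q$th roots and composing with \eqref{eq:first} finishes the
proof.
\end{proof}

\section{The local-global principle}
\label{sec:proof}

We return to the notation of \S\ref{sec:gluing}.  Put
\[
\Gamma_j=\Lambda_j\cap N^\perp,\qquad
\Gamma'_j=\Lambda'_j\cap N^\perp,\qquad
F=P\oplus N,\qquad F_j=F\oplus\Gamma_j.
\]
These have dimensions $n+4$, $n+3$, $2n+3$, and $3n+7$.  As $N$ is
defined over $K$, we have $\Gamma_l=\sigma\Gamma_0$.  The letter
$\Gamma$ will stand for any one of the $\Gamma_j$ or $\Gamma'_j$.  By
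Proposition~\ref{prop:glue}(c), there is a compactification $X$ on
which
\[
\cA=F^\perp\cap\cE,\qquad \cA_j=F_j^\perp\cap\cE,\qquad
F_j^\perp\cap\cE^\vee,\qquad \Gamma\cap\cE^\vee
\]
are subbundles of $\cE$ or $\cE^\vee$.  Anything involving some
$\Gamma$ is understood to be over $\kb$.

\subsection*{Choice of parameters}
Take an ample divisor $H$, supported outside $U$, such that $\cC(H)$ is
globally generated and $M=2H+D$ is very ample.  Each of $\cN$,
$\Gamma\cap\cE^\vee$, and $F_j^\perp\cap\cE^\vee$ pairs with $\cC$ with
rank at least $n+1$ everywhere.  By Lemma~\ref{lem:general}, for a
general $h\in H^0(X,\cC(H))$ the map $b(h,-)$ sends each of them onto
$\cO(H)$.  Let $\cB_j$ be its kernel on $F_j^\perp\cap\cE^\vee$.  The
subbundles $\cB_j\subset\cE^\vee$ and $\cA_j\subset\cE$ have coranks
$3n+8$ and $3n+7$.  So at every point their pairing has rank at least
\[
r-(6n+15)\geq 2^n+n .
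\]

Next choose a large power $Q=2m+1$ of $p$, and put $u=Q/p^2$ and
$L=H+mM$.  Note that $2L+D=QM$.  By Serre vanishing on $X^{1/p^2}$, we
can assume that
\begin{equation}
\label{eq:surjN}
b(h,-)\colon H^0(X^{1/p^2},\cN(uM-H))\longrightarrow
H^0(X^{1/p^2},\cO(uM))
\end{equation}
is surjective.  We take $m$ large enough that
Proposition~\ref{prop:surjective} provides sections
$y_j\in H^0(X_{\kb},\cB_j(L))$ for $0\leq j\leq l$.  We also require
that Lemma~\ref{lem:vanishing} apply to the kernels of $b(h,-)$ on the
bundles $(\Gamma\cap\cE^\vee)(H-D)$.

Finally, choose a further large power $Q'$ of $p$, and put $\eta=1/Q'$
and $K'=K^{1/QQ'}$.  We write $H^0(-)$ for sections on $X^{1/QQ'}$.
The divisor $\Delta=2L+4D-4G$ is supported on $D+G$, and
$2m-2u\geq 4m/3$.  So for $Q'$ large we have
\begin{equation}
\label{eq:eta}
\pm\eta\Delta\leq D+G,\qquad (1-\eta)(2m-2u)\geq m,
\end{equation}
and the maps
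\begin{align}
b(h,-)&\colon H^0\bigl((\Gamma\cap\cE^\vee)(L-D)\bigr)
\longrightarrow H^0(\cO(L+H-D)),
\label{eq:surjGamma}\\
b(y_j,-)&\colon H^0(\cA_j(L))\longrightarrow H^0(\cO(2L))
\notag
\end{align}
are surjective.

Let $Y$ be the $k$-vector space of all $y\in H^0(X,\cE^\vee(L))$ that
are orthogonal to $F$ and to $h$.  Each $y_j$ lies in $Y\otimes\kb$.
For $y\in Y\otimes\kb$, \eqref{eq:lattice} shows that $q(y)$ is a
section of $\cO(2L+D)=\cO(QM)$.  We put
\[
\varphi=q(y)^{1/Q}\in H^0(\cO(M)),
\]
so that $\varphi^mh\in H^0(\cE(L))$.  Write $\varphi_j$ for the value
of $\varphi$ at $y=y_j$.  Multiplying $h$ by a scalar in $k^\times$
affects none of the choices made so far.  Surjectivity is an open
condition, so after multiplying $h$ by a general scalar we can assume
that the maps
\begin{equation}
\label{eq:surjA}
b(y_j+\varphi_j^mh,-)\colon H^0(\cA_j(L))\longrightarrow
H^0(\cO(2L))
\end{equation}
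are surjective for all $j$.

\subsection*{A family of approximate solutions}
Let $d=\dim Y$.  We parametrize $Y$ by $\tau\in\A^d$, taking the
coordinates of $y$ in a basis of $Y$ to be
$\tau_1^{QQ'},\dotsc,\tau_d^{QQ'}$.  Then $\varphi$ is a polynomial in
$\tau$.

\begin{prop}
\label{prop:approx}
There are polynomials $x$ and $E$ in $\tau$, with coefficients in
$V\otimes_K K'$ and in $H^0(\cO(L+H-D))$ respectively, such that
\[
x\equiv y+\varphi^mh \pmod{F\otimes_K K'},\qquad q(x)=\varphi^mE .
\]
\end{prop}
\begin{proof}
Apply a $k$-linear right inverse of \eqref{eq:surjN} to
$\varphi^u=q(y)^{1/p^2}$.  This gives a section $\nu$ of $\cN(uM-H)$
with $b(h,\nu)=\varphi^u$.  Put
\[
x_1=y+\varphi^mh-\varphi^{m-u}(\varphi+q(h))\,\nu .
\]
Since $y$ is orthogonal to $h$ and $\nu$, and $q(y)=\varphi^{2m+1}$,
the value $g=q(x_1)$ is
\[
g=\varphi^{2m-2u}g_0,\qquad\text{where } g_0=(\varphi+q(h))^2q(\nu).
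\]
Here $\varphi+q(h)$ is a section of $\cO(M)$.  By
Proposition~\ref{prop:glue}(a), $g_0$ is a section of
\[
\cO\bigl(2M+2(uM-H)+2D-4G\bigr)=\cO\bigl(\Delta-(2m-2u)M\bigr).
\]

The vector $x_1$ is orthogonal to $P$, and we use $P$ to cancel most of
$g$.  Put
\[
x=x_1+g^{(1-\eta)/2}w-\bigl(g^{(1+\eta)/2}+g^{(1-\eta)/2}q(w)\bigr)e .
\]
The exponents $(1\pm\eta)/2$ are positive integer multiples of $1/Q'$,
as $Q'$ is odd.  Moreover $\varphi$, $\nu$, and $g_0$ are polynomials
in the $\tau_i^{Q'}$ with coefficients defined over $K^{1/Q}$.  So $x$
is a polynomial in $\tau$ with coefficients defined over $K'$, and it
satisfies the stated congruence.  From $b(e,w)=1$ we get
\[
q(x)=q(e)\bigl(g^{1+\eta}+2q(w)g+q(w)^2g^{1-\eta}\bigr).
\]
For $t\in\{1-\eta,1,1+\eta\}$, write
$g^t=\varphi^m\cdot\varphi^{t(2m-2u)-m}g_0^t$.  By \eqref{eq:eta}, the
exponent $t(2m-2u)-m$ is nonnegative.  So $g^t/\varphi^m$ is a
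polynomial in $\tau$, and its values have poles bounded by
\[
t\Delta-mM\leq\Delta+D+G-mM=L+H+5D-3G .
\]
By \eqref{eq:plane}, $q(e)q(w)^i$ is a section of $\cO(3G-6D)$ for
$i=0,1,2$.  Hence $E=q(x)/\varphi^m$ is a polynomial whose values, and
therefore whose coefficients, lie in $H^0(\cO(L+H-D))$.
\end{proof}

\subsection*{A Galois invariant component}
We look for an exact solution of the form $x+z$ with
$z\in H^0(\cA(L))$.  Since $z$ is orthogonal to $F$,
Proposition~\ref{prop:approx} gives
\begin{equation}
\label{eq:Z}
q(x+z)=\varphi^mE+b(y+\varphi^mh,z)+q(z).
\end{equation}
Each term on the right is a section of $\cO(2L)$.  So \eqref{eq:Z}
defines a morphism of finite-dimensional affine spaces over $k$,
\[
\A^d\times H^0(\cA(L))\longrightarrow H^0(\cO(2L)).
\]
Let $Z$ be its fiber over $0$.

For each $\Gamma$, let $Z_\Gamma$ be the variety over $\kb$ of pairs
$(\tau,z)$ such that
\[
y\perp\Gamma,\qquad
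z\in H^0\bigl((\Gamma\cap\cE^\vee)(L-D)\bigr),\qquad b(h,z)=-E .
\]

\begin{lemma}
\label{lem:smooth}
Each $Z_\Gamma$ is an irreducible subvariety of $Z_{\kb}$, and it has a
point above every $\tau$ with $y\perp\Gamma$.  At each point of
$Z_{\Gamma_j}$ with $y=y_j$, the scheme $Z$ is smooth and $x+z\neq 0$.
\end{lemma}
\begin{proof}
We have $(\Gamma\cap\cE^\vee)(-D)\subset\cA$, because $\Gamma\perp F$
and $\cE^\vee(-D)\subset\cE$.  On $Z_\Gamma$ we have $b(y,z)=q(z)=0$,
so \eqref{eq:Z} equals $\varphi^m(E+b(h,z))=0$.  Thus
$Z_\Gamma\subset Z_{\kb}$.  The $\tau$ with $y\perp\Gamma$ form a
linear subspace, since $\kb$ is perfect.  By the surjectivity of
\eqref{eq:surjGamma}, $Z_\Gamma$ is an affine space bundle over this
subspace.

At a point of $Z_{\Gamma_j}$ with $y=y_j$, the derivative of
\eqref{eq:Z} with respect to $z$ is
\[
b(x+z,-)=b(y_j+\varphi_j^mh+z,-).
\]
As $z$ is orthogonal to $\cA_j$, the restriction of this map to
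$H^0(\cA_j(L))$ is \eqref{eq:surjA}, which is surjective.  So $Z$ is
smooth at this point, and $x+z\neq 0$ there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume $(*)$.  Let $1\leq j\leq l$.  Since
$\Gamma'_j\subset\Gamma_{j-1}\cap\Gamma_j$, both $y_{j-1}$ and $y_j$
are orthogonal to $\Gamma'_j$.  By Lemma~\ref{lem:smooth},
$Z_{\Gamma'_j}$ has a point with $y=y_{j-1}$ and a point with $y=y_j$.
The first lies in $Z_{\Gamma_{j-1}}$, the second lies in
$Z_{\Gamma_j}$, and $Z$ is smooth at both.

A smooth point lies on only one irreducible component.  It follows that
each $Z_{\Gamma_j}$ lies in a unique irreducible component of
$Z_{\kb}$, and that this component $Z_0$ is the same for all $j$.  As
$\sigma Z_{\Gamma_0}=Z_{\Gamma_l}$, we conclude that $\sigma Z_0=Z_0$.
Thus $Z_0$ descends to a geometrically irreducible $k$-variety.

The open subset of $Z_0$ where $x+z\neq 0$ is nonempty, so it has a
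$k$-point.  This gives a nontrivial zero of $q$ over $K'$.  But
$[K':K]$ is a power of $p$, hence odd, so $q$ is isotropic over $K$ by
Springer's theorem.  This contradicts $(*)$.
\end{proof}

\section{A finite criterion for isotropy}
\label{sec:consequences}

We now let $K$ be as in Theorem~\ref{thm:main} again.  Applied to the
anisotropic part $q_{\mathrm{an}}$ of a form, the theorem gives a
local-global principle for the Witt index.

\begin{cor}
\label{cor:witt}
If $\dim q_{\mathrm{an}}\geq 2^n+7n+15$, then the Witt index of $q$
over $K$ is the minimum of its Witt indices over the completions at the
divisorial valuations.
\end{cor}

On a good model, only finitely many valuations need to be checked.  By
Gabber's theorem, such a model always exists after an extension of odd
degree, which does not affect isotropy.

\begin{cor}
\label{cor:criterion}
Let $X$ be a smooth connected projective variety of dimension $n$ over
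a finite field of odd characteristic, and let $D\subset X$ be a strict
normal crossings divisor.  Let $q$ be a diagonal form of dimension at
least $2^n+7n+15$ over the function field of $X$, whose coefficients
have even order along every prime divisor outside $D$.  Then $q$ is
isotropic if and only if at each stratum point of $D$ at least one
residue form is isotropic.
\end{cor}
\begin{proof}
Lemma~\ref{lem:blocks} does not use $(*)$, and its proof applies over a
finite field.  It shows that the condition on the residue forms is
equivalent to local isotropy.
\end{proof}

For instance, let $f_1,\dotsc,f_{121}$ be homogeneous polynomials of
even degree over $\F_p$ that define distinct smooth hypersurfaces in
$\P^6$ crossing normally.  At any stratum point, at least $115$ of them
are units, while anisotropic forms over the residue field have
dimension at most $64$.  So the equation $\sum f_iz_i^2=0$ has a
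nontrivial solution in rational functions over $\F_p$.  Tsen--Lang
theory alone requires $129$ terms.

\begin{remark}
Every class in $H^{n+1}(K,\Z/2)$ is a symbol, by \cite[Lemma~6.3]{AS}.
So for $n\geq 6$, Theorem~\ref{thm:main} and the Milnor conjectures
show that $H^{n+1}(K,\Z/2)\to\prod_v H^{n+1}(K_v,\Z/2)$ is injective.
This injectivity is known from \cite{KS}, and it was not used in the
proof.
\end{remark}

\begin{remark}
We do not claim that the bound in Theorem~\ref{thm:main} is optimal.
The term $7n+15$ is the cost of the general position arguments.  The
term $2^n$ is needed in Lemma~\ref{lem:blocks}(c), for the existence of
$\Lambda_0$, and in Proposition~\ref{prop:surjective}.  The method
therefore does not reach forms of dimension $2^n$ over function fields
over $\overline{\F}_p$, the case excluded in \cite[Theorem~1]{AS}.  It
also depends on inseparable extensions of odd degree, and so does not
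apply to function fields over number fields.
\end{remark}

\end{document}
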